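\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newcounter{n}
\numberwithin{n}{section}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[n]{Lemma}
\newtheorem{proposition}[n]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[n]{Remark}

\renewcommand\epsilon\varepsilon
\renewcommand\phi\varphi
\newcommand\V{\mathbb V}
\newcommand\cK{\mathcal K}
\newcommand\cE{\mathcal E}
\newcommand\fh{\mathfrak h}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ising dynamics on nonamenable groups]{Periodic orbits and non-Gibbs stationary states for Ising dynamics on nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

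\begin{abstract}
We consider the heat bath Glauber dynamics of the nearest-neighbour ferromagnetic Ising model with constant couplings. We prove that every finitely generated nonamenable group has a Cayley graph on which this dynamics has periodic orbits, and stationary measures which are not Gibbs. Any Cayley graph of large degree with spectral radius bounded away from one has this property, and in zero field these states appear as soon as the inverse temperature exceeds its critical value. They also exist in a small external field, which yields a dynamical characterisation of amenability. The earlier example of Lammers and Toninelli lives on a tree, with unbounded couplings that single out a direction. Our construction needs neither a tree nor a direction, and covers groups without free subgroups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ising dynamics on groups}
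In the Glauber dynamics of the Ising model, each spin is refreshed at rate one according to its conditional law. The reversible measures of this process are exactly the Gibbs measures. On a finite graph there is no other long-time behaviour. On an infinite graph, free energy may be supplied from infinity. It could then sustain a stationary state which is not Gibbs, or even a law which oscillates forever. We show that both occur for the ordinary Ising model, with a single coupling constant, on a suitable Cayley graph of any nonamenable group.

\subsection{From Euclidean lattices to trees}
On $\mathbb Z^n$, translation-invariant stationary measures are Gibbs \cite{Hol}. For $n\leq2$ the invariance assumption can be dropped \cite{HS}, and periodic orbits do not exist \cite{JK}. The proofs compare the entropy produced inside a box with the entropy that crosses its boundary.

Lammers and Toninelli \cite{LT} showed that the conclusion can fail on a regular tree. Their couplings grow without bound from one generation to the next, so that each vertex essentially obeys the majority of its children. They attributed the phenomenon to the nonamenability and nonunimodularity of the directed tree, and asked whether it survives with constant couplings. We know of no published example with bounded couplings, on any graph.

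Our results isolate the role of nonamenability. Cayley graphs are unimodular, and the model that we study has all the symmetries of the graph. Theorem~\ref{thm:zero} shows that, on nonamenable Cayley graphs of large degree, non-Gibbs stationary states appear immediately below the critical temperature. Theorem~\ref{thm:field} constructs them in an external field. Theorem~\ref{thm:amen} deduces that a group is amenable if and only if, on all its Cayley graphs, stationarity implies the Gibbs property in every nonzero field.

\subsection{How nonamenability creates oscillations}
Let $P$ be the transition kernel of simple random walk on a graph of degree $d$, and put $b=\beta d$. The mean field equation for the magnetisation is $\dot m=-m+\tanh(bPm)$. Its linearisation at zero has the periodic solution $e^{i\omega t}u$ when $bPu=(1+i\omega)u$. As $P$ is symmetric, such a function $u$ cannot be square summable. On a nonamenable group, however, $P$ has norm $\rho<1$ on $\ell^2$ and norm $1$ on $\ell^\infty$. For $1<b<1/\rho$, the linearised equation is thus stable in $\ell^2$ and unstable in $\ell^\infty$, with a threshold exponent in between. Just on the unstable side of the threshold we find a solution $u$ with $\omega\neq0$. The nonlinear terms decay faster than $u$, so they fall on the stable side and only cause a small correction.

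The mean field equation is not accurate enough to run this argument, because the instability amplifies its errors. We need the exact linearisation of the particle system, with a remainder that is small in terms of the actual, oscillating, local field. Section~\ref{sec:centred} provides this by subtracting the mean from the local field. Section~\ref{sec:linear} solves the exact linear problem, and Section~\ref{sec:orbits} constructs the orbits.

\subsection{Further questions}
Our proof needs large degree and $\beta d<1/\rho$. It includes regular trees of large degree, but it does not reach the limit $\beta\to\infty$ considered in \cite{LT}, and it says nothing about $\mathbb Z^n$. Does every nonamenable Cayley graph carry a non-Gibbs stationary measure for every $\beta>\beta_c$? For the nonuniqueness phase of percolation, a well-chosen Cayley graph of each nonamenable group was treated first \cite{PS,Tho}, and the general case was announced only recently \cite{OAI}.

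\subsection{Related literature}
Jonasson and Steif \cite{JS} characterised amenability by uniqueness of the Gibbs measure in nonzero field. Theorem~\ref{thm:amen} is a dynamical counterpart, and its amenable half follows from their result. Equilibrium models on highly nonamenable graphs were studied by Schonmann \cite{Sch}, and $\ell^p$ thresholds for two-point functions by Hutchcroft \cite{Hut2}. Shriver \cite{Shr} extended Holley's theorem to invariant measures on a class of groups that includes free groups. Our orbits are not invariant under the group.

Two parts of the proof adapt known ideas. Lemma~\ref{lem:poincare} combines the method of Bakry and \'Emery \cite{BE} with a spectral form of Dobrushin's condition, as in \cite{Hay}. Section~\ref{sec:linear} is inspired by the theorem of Samei and Wiersma \cite{SW} that the $\ell^1$ algebra of a nonamenable group has Hermitian elements with nonreal spectrum. They interpolate between algebras of convolution operators on $\ell^p$. We use similar algebras, whose duals go back to Herz \cite{Her}, but give a direct argument suited to the dynamics.

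\section{Definitions and main results}

\begin{definition*}[Cayley graphs]
Let $\Gamma$ be an infinite group with identity $o$, and let $\Sigma\not\ni o$ be a finite symmetric generating set. The Cayley graph $G$ has vertex set $\V=\Gamma$, with $x\sim xs$ for $s\in\Sigma$. Its degree is $d=|\Sigma|$. Write $|x|=\dist(o,x)$ and $P(x,y)=d^{-1}1_{x\sim y}$. The \emph{spectral radius} $\rho(G)$ is the norm of $P$ on $\ell^2(\V)$. It is at least $d^{-1/2}$, and it is less than one exactly when $\Gamma$ is nonamenable \cite{Kes}. \emph{Invariant} always means invariant under left multiplication by $\Gamma$.
\end{definition*}

\begin{definition*}[Ising dynamics]
Fix $\beta>0$ and $h\in\mathbb R$, and put $b=\beta d$. For a function $f$ on $\{\pm1\}^\V$, let $\partial_xf$ be half the difference between its values with $\sigma_x=+1$ and with $\sigma_x=-1$. The Ising dynamics has generator
\[
 Lf=\sum_z\bigl(\tanh(b(P\sigma)_z+h)-\sigma_z\bigr)\partial_zf
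\]
and semigroup $S_t$. A measure is \emph{Gibbs} if the conditional mean of each $\sigma_z$ given the other spins is $\tanh(\beta\sum_{y\sim z}\sigma_y+h)$. A \emph{periodic orbit} is a family of probability measures $\mu_t=\mu_0S_t$ which is periodic in $t$ and not constant.
\end{definition*}

Gibbs measures are reversible. If the Gibbs measure is unique, then it is the only stationary measure, because the dynamics is attractive \cite[Section~IV.2]{Lig}. Let $\beta_c$ be the infimum of the $\beta$ for which there are several Gibbs measures at $h=0$. Recall that $\beta_c\geq1/d$.

\subsection{Zero field}

\begin{theorem}[Onset at the critical point]\label{thm:zero}
Fix $\rho\in(0,1)$ and $b_0\in(1,1/\rho)$. There is a $d_0$ such that on every Cayley graph with $d\geq d_0$ and $\rho(G)\leq\rho$, for $h=0$ and all $\beta\leq b_0/d$, the following are equivalent:
\begin{enumerate}
\item $\beta>\beta_c$;
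\item the dynamics has a periodic orbit;
\item the dynamics has a stationary measure which is not reversible, and hence not Gibbs.
\end{enumerate}
Moreover, $\beta_cd\to1$ as $d\to\infty$, uniformly over such graphs.
\end{theorem}

\begin{remark}\label{rem:thom}
By \cite[Theorem~1]{Tho}, every finitely generated nonamenable group has finite symmetric generating sets of arbitrarily small spectral radius. Removing $o$ from such a set at most doubles the spectral radius, and $d\geq\rho(G)^{-2}$. So for every $A>1$, every such group has a Cayley graph with periodic orbits for all $\beta\in(\beta_c,A\beta_c]$.
\end{remark}

\begin{remark}
If $\mathcal T_k$ is the $k$-regular tree and $k$ is large, the theorem applies to $\mathcal T_k$, $\mathcal T_k\times\mathcal T_k$ and $\mathcal T_k\times\mathbb Z^k$. It also applies to \emph{any} nonamenable Cayley graph once each vertex is replaced by $N$ copies, for $N$ large. Indeed, the generating set $\Sigma\times\mathbb Z/N$ of $\Gamma\times\mathbb Z/N$ has the same spectral radius as $\Sigma$.
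\end{remark}

\subsection{External field}
Let $h_c(b)=\max_{H\geq0}(b\tanh H-H)$, which is positive for $b>1$. The mean field equation $m=\tanh(bm+h)$ has three solutions exactly when $|h|<h_c(b)$.

\begin{theorem}[Periodic orbits in a field]\label{thm:field}
For every $\rho\in(0,1)$ there is a $b_1>1$ with the following property. If $1<b<b_1$ and $|h|<h_c(b)$, then there is a $d_0$ such that on every Cayley graph with $d\geq d_0$ and $\rho(G)\leq\rho$, the dynamics with parameters $\beta=b/d$ and $h$ has a periodic orbit and a stationary measure which is not Gibbs.
\end{theorem}

\begin{theorem}[Characterisation of amenability]\label{thm:amen}
An infinite finitely generated group is nonamenable if and only if, on one of its Cayley graphs and for some $\beta>0$ and $h\neq0$, the Ising dynamics has a stationary measure which is not Gibbs. The same holds with a periodic orbit in place of such a measure.
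\end{theorem}

\subsection{The orbits and their basins}

\begin{theorem}[A continuum of periods]\label{thm:orbits}
Assume the setting of Theorem~\ref{thm:zero} with $\beta>\beta_c$, or that of Theorem~\ref{thm:field}. For all $\omega$ in a subset of $(0,\infty)$ of positive Lebesgue measure, there is a periodic orbit $(\mu_t)$ of minimal period $2\pi/\omega$. It attracts $\mu_0$-almost every configuration $\sigma$, in the sense that $S_tf(\sigma)-\mu_t(f)\to0$ for all continuous $f$. The time averages of these orbits give uncountably many non-Gibbs stationary measures.
\end{theorem}

\section{The centred dynamics}\label{sec:centred}

From now on, fix $\rho\in(0,1)$ and $b_0\in(1,1/\rho)$, and assume $\rho(G)\leq\rho$ and $1\leq b\leq b_0$. Put $\epsilon=d^{-1/2}$. The constants $C,c>0$ depend only on $(\rho,b_0)$, and $d$ is taken large in terms of these two numbers. Constants denoted by $M$ may also depend on $d$. All of them may change from line to line. Inequalities between kernels, or between functions on $\V$, are entrywise.

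\subsection{Time-dependent fields}
We allow measurable fields $\fh_z(s)$ with $|\fh|\leq b_0+2$, and set
\[
 T_z=\tanh(b(P\sigma)_z+\fh_z(s)),\qquad q_z=1-T_z^2,\qquad L_sf=\sum_z(T_z-\sigma_z)\partial_zf .
\]
Write $S_{s,t}$ for the evolution operators, $\mu_s$ for the law at time $s$, and $m_x(s)=\mu_s(\sigma_x)$. For a weight $w\geq0$, put $\tn f_w=\sum_xw(x)\|\partial_xf\|_\infty$. We work with continuous functions satisfying $\tn f_1<\infty$, on which the following calculus is standard \cite[Section~I.3]{Lig}. Differential relations in time are meant in integrated form.

With $|\nabla f|^2=\sum_z(\partial_zf)^2$, we have $L_sf^2-2fL_sf=2\cE_s(f)$, where
\[
 \cE_s(f)=\sum_z(1-\sigma_zT_z)(\partial_zf)^2,\qquad c|\nabla f|^2\leq\cE_s(f)\leq2|\nabla f|^2 .
\]
Let $\sigma^x$ be $\sigma$ flipped at $x$. The product rule $\partial_x(fg)=f\partial_xg+(\partial_xf)g(\sigma^x)$ gives
\begin{equation}\label{eq:comm}
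\begin{aligned}
 \partial_xL_sf&=L_s\partial_xf-\partial_xf+\sum_z(\partial_xT_z)(\partial_zf)(\sigma^x),\\
 (\partial_zf)(\sigma^x)&=\partial_zf-2\sigma_x\partial_z\partial_xf .
\end{aligned}
\end{equation}
By the mean value theorem,
\begin{equation}\label{eq:dT}
 0\leq\partial_xT_z\leq bP(x,z),\qquad|\partial_xT_z-bP(x,z)q_z|\leq C\epsilon^2P(x,z).
\end{equation}
In particular, Cauchy--Schwarz gives $|\sum_z(\partial_xT_z)\partial_zg|\leq b\epsilon|\nabla g|$.

By \eqref{eq:comm}, the functions $\psi_x(s)=\partial_xS_{s,t}f$ satisfy
\begin{equation}\label{eq:mild}
 \psi_x(s)=e^{s-t}S_{s,t}\partial_xf+\int_s^te^{s-s'}S_{s,s'}\Bigl[\sum_z(\partial_xT_z)\psi_z(s')(\sigma^x)\Bigr]ds'.
\end{equation}
Iterating, we see that $S_{s,t}$ preserves increasing functions, and that
\begin{equation}\label{eq:lip}
 \|\partial_xS_{s,t}f\|_\infty\leq\sum_ye^{(t-s)(bP-I)}(x,y)\|\partial_yf\|_\infty .
\end{equation}
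Finally, if $\mu'$ evolves under a second field $\fh'$, then
\begin{equation}\label{eq:duhamel}
 (\mu'_t-\mu_t)(f)=(\mu'_{t_0}-\mu_{t_0})(S_{t_0,t}f)+\int_{t_0}^t\sum_z\mu'_s\bigl((T'_z-T_z)\partial_zS_{s,t}f\bigr)ds .
\end{equation}

Put $\kappa=(1-b_0\rho)/2$. Call a probability measure $\mu$ \emph{concentrated} if $\Var_\mu(f)\leq\frac2\kappa\mu(|\nabla f|^2)$ for all local $f$. The inequality then extends to all our test functions. Dirac masses are concentrated, and so are weak limits of concentrated measures.

\begin{lemma}\label{lem:poincare}
We have $|\nabla S_{s,t}f|^2\leq e^{-2\kappa(t-s)}S_{s,t}|\nabla f|^2$, and concentrated measures remain concentrated under the evolution. The free Gibbs measure at $h=0$ is concentrated.
\end{lemma}

\begin{proof}
Let $\psi_x=\partial_xS_{s,t}f$. By \eqref{eq:comm} and \eqref{eq:dT},
\[
 (\partial_s+L_s)\psi_x^2\geq2\psi_x^2-2b|\psi_x|(P|\psi|)_x-4b\epsilon|\psi_x||\nabla\psi_x|+2c|\nabla\psi_x|^2 .
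\]
The last two terms add up to at least $-C\epsilon^2\psi_x^2$. Summing over $x$, the right side is at least $2(1-b_0\rho-C\epsilon^2)\sum_x\psi_x^2\geq2\kappa\sum_x\psi_x^2$. This proves the gradient bound. If $\mu_0$ is concentrated, then
\begin{align*}
 \Var_{\mu_t}(f)&=\Var_{\mu_0}(S_{0,t}f)+2\int_0^t\mu_s(\cE_s(S_{s,t}f))\,ds\\
 &\leq\Bigl(\frac2\kappa e^{-2\kappa t}+4\int_0^te^{-2\kappa s}ds\Bigr)\mu_t(|\nabla f|^2)=\frac2\kappa\mu_t(|\nabla f|^2).
\end{align*}
The same computation applies on a finite induced subgraph, with $P$ replaced by its restriction. Start from a Dirac mass, let $t\to\infty$, and then let the subgraph grow. This gives the last claim.
\end{proof}

\subsection{Prescribing the mean local field}
Fix an initial law at time $t_0$ and a measurable function $H:[t_0,\infty)\times\V\to[-2,2]$. The \emph{centred dynamics} $\mu^H$ is the evolution under the field
\[
 \fh(s)=H(s)-bPm(s).
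\]
Thus $H_z$ is the mean of the argument of $\tanh$ in $T_z$. By \eqref{eq:lip} and \eqref{eq:duhamel}, this is a Volterra equation for $\fh$ which is Lipschitz in the supremum norm, so it has a unique solution. We recover the Ising dynamics when $\fh\equiv h$.

Given $t$ and a local function $f$, define functions $\phi_s$ and numbers $a_z(s)$, for $t_0\leq s\leq t$, by
\begin{equation}\label{eq:adjoint}
 \phi_s=S_{s,t}f-\int_s^t\sum_za_z(s')\,S_{s,s'}\bigl[b(P\sigma)_z\bigr]ds',\qquad a_z(s)=\mu_s(q_z\partial_z\phi_s).
\end{equation}
By \eqref{eq:lip}, this is a linear Volterra equation for $a$ with a unique solution in $\ell^1(\V)$. The next lemma identifies $a$ as the linear response to $H$.

Call a bounded function $w\geq0$ \emph{tame} if $w(x)\leq2d\,w(y)$ whenever $x\sim y$. Put $\tn f_{w,2}=\tn f_{w^2}+\sum_zw(z)\tn{\partial_zf}_w$, so that $\tn{\sigma_x}_{w,2}=w(x)^2$.

\begin{lemma}\label{lem:short}
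Suppose that $H$ and $H+U$ take values in $[-2,2]$, and that $|U(s)|\leq w$ for all $s$, with $w$ tame. Then
\[
 \Bigl|\mu^{H+U}_t(f)-\mu^H_t(f)-\int_{t_0}^t\sum_za_z(s)U_z(s)\,ds\Bigr|\leq Me^{M(t-t_0)}\tn f_{w,2}.
\]
\end{lemma}

\begin{proof}
Take $t_0=0$. By adding to $w$ a constant which is later sent to zero, we may assume $\inf w>0$. Since $Pw\leq Mw$ and $Pw^2\leq Mw^2$, \eqref{eq:lip} shows that $S_{s,t}$ multiplies $\tn\cdot_w$ and $\tn\cdot_{w^2}$ by at most $e^{M(t-s)}$. The same holds for $\tn\cdot_{w,2}$, as one sees by iterating \eqref{eq:mild} with the bound
\[
 \tn{(\partial_xT_z)\psi(\sigma^x)}_w\leq M1_{x\sim z}\bigl(w(z)\|\psi\|_\infty+\tn\psi_w\bigr).
\]
Similarly, \eqref{eq:adjoint} gives $\sum_z|a_z(s)|w(z)^2\leq Me^{M(t-s)}\tn f_{w^2}$.

Let $\tilde\mu$, $\tilde m$ and $\tilde\fh=U-bP\tilde m$ denote the differences between the two solutions. By \eqref{eq:duhamel} and Gr\"onwall's lemma, $|\tilde\fh(s)|\leq Me^{Ms}w$ and $|\tilde\mu_s(g)|\leq Me^{Ms}\tn g_w$ for all $g$. In \eqref{eq:duhamel}, first replace $T'_z-T_z$ by $q_z\tilde\fh_z$, with an error of at most $\tilde\fh_z^2$. Then replace $\mu'_s$ by $\mu_s$, using the bound on $\tilde\mu_s$ with $g=q_z\partial_zS_{s,t}f$. We obtain
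\begin{equation}\label{eq:lin}
 \tilde\mu_t(f)=\int_0^t\sum_z\mu_s(q_z\partial_zS_{s,t}f)\,\tilde\fh_z(s)\,ds+\Delta_t(f),
\end{equation}
with $|\Delta_t(f)|\leq Me^{Mt}\tn f_{w,2}$.

Now insert \eqref{eq:adjoint} into $\int\sum_za_z\tilde\fh_z$. Apply \eqref{eq:lin} to $f$ at time $t$, and to $b(P\sigma)_z$ at time $s'$. This gives the identity
\begin{equation}\label{eq:identity}
 \tilde\mu_t(f)-\int_0^t\sum_za_z(\tilde\fh+bP\tilde m)_z\,ds=\Delta_t(f)-\int_0^t\sum_za_z(s)\,\Delta_s\bigl(b(P\sigma)_z\bigr)ds .
\end{equation}
The lemma follows, because $\tilde\fh+bP\tilde m=U$.
\end{proof}

Taking $w$ constant shows that $\eta\mapsto\mu_t^{H+\eta U}(f)$ is differentiable, with derivative $\int\sum_za_zU_z$, where $a$ is computed along $\mu^{H+\eta U}$. The key estimate is that centring makes $a$ decay, uniformly in $H$.

\begin{proposition}\label{pro:key}
There is a $\gamma\in(0,\frac14]$, depending only on $(\rho,b_0)$, such that the following holds with
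\[
 \cK=\sum_{n\geq0}\Bigl(\frac b{1+\gamma}\Bigr)^nP^n .
\]
If the initial law is concentrated, then
\begin{equation}\label{eq:keya}
 \int_{t_0}^te^{\gamma(t-s)}|a_z(s)|\,ds\leq C\sum_x\|\partial_xf\|_\infty\cK(x,z).
\end{equation}
For $f=\sigma_x$ we have, more precisely,
\begin{equation}\label{eq:keyb}
 \int_{t_0}^te^{\gamma(t-s)}\bigl|a_z(s)-e^{s-t}\mu_s(q_x)1_{z=x}\bigr|\,ds\leq C\epsilon\,\cK(x,z).
\end{equation}
If $b\leq1+\gamma$, then also $\sum_z\mu_s(|\partial_z\phi_s|)\leq Ce^{-\gamma(t-s)}\tn f_1$.
\end{proposition}

\begin{proof}
Use the variable $\tau=t-s$, and denote derivatives in $\tau$ by a prime. Let $\psi_x=\partial_x\phi_s$. By \eqref{eq:adjoint} and \eqref{eq:comm},
\[
 \psi_x'=L_s\psi_x-\psi_x+F_x+E_x,
\]
where
\begin{align*}
 F_x&=b\sum_zP(x,z)\bigl(q_z\psi_z-\mu_s(q_z\psi_z)\bigr),\\
 E_x&=\sum_z\bigl(\partial_xT_z-bP(x,z)q_z\bigr)\psi_z-2\sigma_x\sum_z(\partial_xT_z)\partial_z\psi_x .
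\end{align*}
The effect of centring is that $F_x$ has mean zero. Define
\[
 \bar\psi_x=\mu_s(\psi_x),\quad v_x=\Var_{\mu_s}(\psi_x)^{1/2},\quad g_x=\mu_s(|\nabla\psi_x|^2)^{1/2},\quad j_x=|\bar\psi_x-e^{-\tau}\bar\psi^0_x|,
\]
where a superscript $0$ refers to $\tau=0$.

By Lemma~\ref{lem:poincare}, $\mu_s$ is concentrated. Hence $v_x\leq Cg_x$ and $\Var_{\mu_s}(q_z)\leq C\epsilon^2$. Write $q_z\psi_z=q_z(\psi_z-\bar\psi_z)+\bar\psi_zq_z$, and recall that $0\leq q_z\leq1$. Together with \eqref{eq:dT}, this gives, in $L^2(\mu_s)$,
\[
 \|F_x\|\leq b(Pv)_x+C\epsilon(P|\bar\psi|)_x,\qquad\|E_x\|\leq C\epsilon^2\bigl(P(|\bar\psi|+v)\bigr)_x+C\epsilon g_x .
\]
The mean and the variance evolve according to
\[
 \bar\psi_x'=-\bar\psi_x+\mu_s(E_x),\qquad\tfrac12(v_x^2)'=-v_x^2-\mu_s(\cE_s(\psi_x))+\operatorname{Cov}_{\mu_s}(\psi_x,F_x+E_x).
\]
Since $\mu_s(\cE_s(\psi_x))\geq cg_x^2\geq cv_xg_x$, we deduce that
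\[
 j_x'\leq-j_x+\|E_x\|,\qquad v_x'\leq-v_x-cg_x+\|F_x\|+\|E_x\| .
\]
To justify the division by $v_x$, replace it by $(v_x^2+\eta)^{1/2}$ and let $\eta\downarrow0$ in the integrated inequality.

Put $y=v+2j$. For large $d$, half of the term $-cg_x$ absorbs all the terms $C\epsilon g_x$. The other half is at most $-3\gamma v_x$ for a suitable $\gamma\in(0,\frac14]$, which we now fix. Using $|\bar\psi|\leq j+e^{-\tau}|\bar\psi^0|$ and $2-2\gamma\geq1+2\gamma$, we arrive at
\begin{equation}\label{eq:y}
 y'+\gamma y\leq-(1+2\gamma)(v+j)+(b+C\epsilon)P(v+j)+C\epsilon e^{-\tau}P|\bar\psi^0| .
\end{equation}

Let $Y=\int_0^{t-t_0}e^{\gamma\tau}(v+j)\,d\tau$, an element of $\ell^1(\V)$. Multiply \eqref{eq:y} by $e^{\gamma\tau}$ and integrate. For large $d$ this yields
\[
 Y\leq\frac b{1+\gamma}PY+v^0+C\epsilon P|\bar\psi^0| .
\]
As $b\rho<1$, we may iterate this inequality in $\ell^2$. Since $P\cK\leq2\cK$, the result is $Y\leq\cK v^0+C\epsilon\cK|\bar\psi^0|$. Now
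\[
 |a_z-e^{-\tau}\mu_s(q_z)\bar\psi_z^0|\leq v_z+j_z .
\]
Both $v^0_x$ and $|\bar\psi^0_x|$ are at most $\|\partial_xf\|_\infty$, which proves \eqref{eq:keya}. For $f=\sigma_x$ we have $v^0=0$ and $\bar\psi^0=1_{\{x\}}$, which proves \eqref{eq:keyb}.

If $b\leq1+\gamma$, summing \eqref{eq:y} over the vertices gives $\|y\|_1'+\gamma\|y\|_1\leq Ce^{-\tau}\tn f_1$. The last claim follows, as $\mu_s(|\psi_z|)\leq y_z+e^{-\tau}|\bar\psi^0_z|$.
\end{proof}

\subsection{Background states}
Our orbits will oscillate around a \emph{background}. By this we mean an invariant, concentrated measure $\nu$ which is stationary for $L$ and satisfies $|H_0|\leq1$, where
\[
 m_0=\nu(\sigma_o),\qquad H_0=h+bm_0 .
\]
A background is a constant solution of the centred dynamics with $H\equiv H_0$. Put $\bar q=\nu(q_o)$. By concentration, $\Var_\nu((P\sigma)_o)\leq C\epsilon^2$, and by stationarity $m_0=\nu(T_o)$. Therefore
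\begin{equation}\label{eq:mf}
 |m_0-\tanh H_0|+|\bar q-\cosh^{-2}H_0|\leq C\epsilon .
\end{equation}

In the setting of Theorem~\ref{thm:zero} we take $\nu$ to be the free Gibbs measure. It is a background with $H_0=0$, by Lemma~\ref{lem:poincare}. For Theorem~\ref{thm:field} we fix $b_0=\rho^{-1/2}$ and $b_1=\min(b_0,1+\gamma/4)$, and use the following background.

\begin{lemma}\label{lem:background}
Let $1<b<b_1$ and $|h|<h_c(b)$. There is a $c_1=c_1(b,h)>0$ such that for all large $d$, depending also on $b$ and $h$, there is a background with $b\bar q\geq1+c_1$.
\end{lemma}

\begin{proof}
Run the centred dynamics with a constant $H\in[-1,1]$, started at time $0$ from the all-plus configuration. Let $\tilde\mu_t=\mu_tL_t$, $\tilde m$ and $\tilde\fh=-bP\tilde m$ now denote time derivatives. Apply \eqref{eq:duhamel} with $\mu'_s=\mu_{s+\eta}$, and differentiate at $\eta=0$. This gives \eqref{eq:lin} with $\Delta_t(f)=\tilde\mu_0(S_{0,t}f)$. Then \eqref{eq:identity} reads $\tilde\mu_t(f)=\tilde\mu_0(\phi_0)$. By Proposition~\ref{pro:key},
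\[
 \Bigl|\frac d{dt}\mu_t(f)\Bigr|=|\mu_0(L_0\phi_0)|\leq2\sum_z\mu_0(|\partial_z\phi_0|)\leq Ce^{-\gamma t}\tn f_1 .
\]
So $\mu_t$ converges, uniformly in $H$, to a measure $\nu_H$ which depends continuously on $H$. This measure is invariant and concentrated. Since $\mu_t(L_tf)\to0$, it is a background for the field $h(H)=H-b\nu_H(\sigma_o)$. By \eqref{eq:mf}, $h(H)=H-b\tanh H+O(\epsilon)$.

The maximum defining $h_c(b)$ is attained where $\cosh^2H=b$. We can therefore choose $H_1\in(0,1)$ with $\cosh^2H_1<b$ and $b\tanh H_1-H_1>|h|$. For large $d$, the intermediate value theorem gives $H_0\in[-H_1,H_1]$ with $h(H_0)=h$. The bound on $\bar q$ follows from \eqref{eq:mf}.
\end{proof}

\section{The linear problem}\label{sec:linear}

In the rest of the proof we are in the setting of Theorem~\ref{thm:zero} with $\beta>\beta_c$, or in that of Theorem~\ref{thm:field}. The measure $\nu$ is the background chosen above.

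\subsection{Kernels and norms}
For an invariant kernel $K$ and $\theta\in[0,1]$, let $\|K\|_\theta$ be the operator norm on $\ell^{1/\theta}(\V)$ of the kernel $|K|$. Row sums and column sums agree, so $\|K\|_\theta\leq\|K\|_0=\sum_y|K(o,y)|$. For nonnegative kernels and entrywise powers and products, two applications of H\"older's inequality give
\begin{equation}\label{eq:holder}
 \|K_0^{1-s}K_1^s\|_{(1-s)\theta_0+s\theta_1}\leq\|K_0\|_{\theta_0}^{1-s}\|K_1\|_{\theta_1}^s\qquad(0<s<1).
\end{equation}
Let $\lambda(\theta)=\lim_n\|P^n\|_\theta^{1/n}$. This function is log-convex and symmetric about $\frac12$. Testing on the indicator of the support of $P^n(o,\cdot)$ shows that $\lambda(\theta)\geq d^{-\theta}$. Hence $\lambda$ is continuous and nonincreasing on $[0,\frac12]$, with $\lambda(0)=1$ and $\lambda(\frac12)=\rho(G)$. The series defining $\cK$ converges in $\|\cdot\|_\theta$ whenever $b\lambda(\theta)<1+\gamma$.

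To measure the decay of a function $w$ on $\V$, we use the dual norm
\[
 [w]_\theta=\sup\bigl\{(K|w|)(o):K\geq0\text{ invariant of finite range},\ \|K\|_\theta\leq1\bigr\}.
\]
For $k>1$ with $k\theta\leq1$, it satisfies
\begin{equation}\label{eq:dual}
 \|w\|_\infty\leq[w]_\theta,\qquad[Kw]_\theta\leq\|K\|_\theta[w]_\theta,\qquad[|w|^k]_{k\theta}\leq[w]_\theta^k .
\end{equation}
For the first bound, test against the isometries $J_y(x,z)=1_{z=xy}$. The second follows from submultiplicativity. For the third, assume $[w]_\theta=1$ and take $K\geq0$ of finite range. Let $K^{(i)}$ be the invariant kernel with $K^{(i)}(o,y)=K(o,y)|w(y)|^i$, and put $Z=(K|w|^k)(o)=\|K^{(k)}\|_0$. By \eqref{eq:holder},
\[
 Z=(K^{(k-1)}|w|)(o)\leq\|K^{(k-1)}\|_\theta\leq Z^{1-1/k}\|K\|_{k\theta}^{1/k},
\]
so that $Z\leq\|K\|_{k\theta}$.

\subsection{The response kernels}
Let $a(\tau)(x,z)$ be the coefficient $a_z(t-\tau)$ of \eqref{eq:adjoint} for $f=\sigma_x$, computed along the constant solution $\nu$. Also put
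\[
 r(\tau)(x,z)=\nu(q_z\partial_zS_\tau\sigma_x).
\]
These invariant kernels describe the response to $H$ and to $\fh$, respectively. By attractiveness and \eqref{eq:lip}, $0\leq r(\tau)\leq e^{\tau(bP-I)}$. Writing $*$ for convolution in time, \eqref{eq:adjoint} becomes
\begin{equation}\label{eq:volterra}
 r=a+a*(bPr).
\end{equation}

Denote Laplace transforms by hats, so that $\hat r(\zeta)=\int_0^\infty e^{-\zeta\tau}r(\tau)\,d\tau$. For $\operatorname{Re}\zeta\geq0$, Proposition~\ref{pro:key} gives
\begin{equation}\label{eq:laplace}
 |\hat r(\zeta)|\leq\hat r(0)\leq\sum_n(bP)^n,\qquad\Bigl|\hat a(\zeta)-\frac{\bar q}{1+\zeta}I\Bigr|\leq C\epsilon\cK .
\end{equation}
All these kernels have finite $\|\cdot\|_{1/2}$ norm. With $R=I+bP\hat r$, equation \eqref{eq:volterra} therefore transforms into
\begin{equation}\label{eq:resolvent}
 \hat r=\hat aR,\qquad(I-bP\hat a)R=I .
\end{equation}
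Let $\hat r_n$ be the restriction of $\hat r$ to pairs at distance $n$. Choose $\eta_0>0$ with $b_0\rho\leq(1-\eta_0)e^{-\eta_0}$. Since $\hat r(-\eta_0)\leq\sum_i(bP)^i(1-\eta_0)^{-i-1}$, and only terms with $i\geq n$ reach distance $n$,
\begin{equation}\label{eq:decay}
 \|\hat r_n(0)\|_{1/2}\leq\|\hat r_n(-\eta_0)\|_{1/2}\leq Ce^{-\eta_0n}.
\end{equation}

Define the threshold
\[
 \theta_*=\inf\{\theta\in[0,\tfrac12]:\|\hat r(0)\|_\theta<\infty\}.
\]
Then $\theta_*<\frac12$, because $b\lambda(\theta)<1$ near $\frac12$. By \eqref{eq:holder} and \eqref{eq:decay}, the series $\sum_n\hat r_n(0)$ converges in $\|\cdot\|_\theta$ for every $\theta\in(\theta_*,\frac12]$.

\begin{lemma}\label{lem:threshold}
We have $\theta_*>0$ and $b\lambda(\theta_*)<1+\gamma/2$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:claim}
 \theta\in(\theta_*,\tfrac12]\ \text{ and }\ b\lambda(\theta)\leq1+\gamma/2\quad\Longrightarrow\quad b\bar q\lambda(\theta)\leq1+C\epsilon .
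\end{equation}
Indeed, $R=R(0)$ satisfies $R\geq I$ and $\|R\|_\theta<\infty$. By \eqref{eq:laplace} and \eqref{eq:resolvent}, $b\bar qPR\leq(I+C\epsilon\cK)R$. Since $P$ commutes with $\cK$, induction gives
\[
 (b\bar qP)^n\leq(b\bar qP)^nR\leq(I+C\epsilon\cK)^nR .
\]
The spectral radius of $\cK$ on $\ell^{1/\theta}$ is at most $\sum_n(b\lambda(\theta)/(1+\gamma))^n\leq C$. Taking norms and $n$th roots proves \eqref{eq:claim}.

In the setting of Theorem~\ref{thm:field}, the second assertion holds because $b<1+\gamma/4$. If $\theta_*$ were zero, letting $\theta\downarrow0$ in \eqref{eq:claim} would contradict Lemma~\ref{lem:background} for large $d$.

Now assume the setting of Theorem~\ref{thm:zero}, where $\bar q\geq1-C\epsilon$. If $b\lambda(\theta_*)\geq1+\gamma/2$, then some $\theta\in(\theta_*,\frac12)$ has $b\lambda(\theta)=1+\gamma/4$. This contradicts \eqref{eq:claim} for large $d$.

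It remains to show that $\theta_*>0$ for every $\beta>\beta_c$. Write $\langle\cdot\rangle_\beta$ for the free Gibbs measure. Reversibility and the Gibbs property give
\[
 -\nu(\sigma_zLf)=\nu((1-\sigma_zT_z)\partial_zf)=\nu(q_z\partial_zf).
\]
So $r(\tau)(x,z)=-\frac d{d\tau}\nu(\sigma_zS_\tau\sigma_x)$. As $\Var_\nu(S_\tau\sigma_x)\to0$ by Lemma~\ref{lem:poincare}, we get $\hat r(0)(x,z)=\langle\sigma_x\sigma_z\rangle_\beta$.

Choose $\beta_c<\beta'<\beta<\beta''<1/(d\rho)$. A plus boundary condition outside the ball of radius $n$ is a field of at most $\beta'd$ on its outer sphere. By the GHS and Griffiths inequalities, the spontaneous magnetisation at $\beta'$ therefore satisfies
\begin{equation}\label{eq:ghs}
 0<m^*(\beta')\leq\beta'd\sum_{|y|=n}\langle\sigma_o\sigma_y\rangle_{\beta'}\qquad\text{for all }n .
\end{equation}
Fisher's bound \cite{Fis} gives $\langle\sigma_o\sigma_y\rangle_{\beta''}\leq\sum_n(\beta''dP)^n(o,y)$, which decays exponentially in $|y|$.

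Let $\mathbb P_p$ be the random-cluster measure with cluster weight $2$ on a large ball. Let $D$ be the least number of closed edges on a path from $o$ to $y$. For $p=1-e^{-2\beta}$, the probability $\mathbb P_p(D=0)$ is the free two-point function of the ball. By \cite[Section~3.5]{Gri}, for $0<p<p''<1$ and all integers $i\geq0$,
\[
 \frac d{dp}\log\mathbb P_p(D=0)\geq\mathbb E_p[D],\qquad\mathbb P_p(D\leq i)\leq A^i\,\mathbb P_{p''}(D=0),
\]
where $A$ depends only on $p$ and $p''$. The second inequality and the decay at $\beta''$ show that $\mathbb E_p[D]\geq\eta|y|$ at $\beta$, for some $\eta>0$ and all large $|y|$. By monotonicity, the same holds for all smaller $p$.

Integrate the first inequality from $\beta'$ to $\beta$, and let the ball grow. We find $\eta'>0$ such that $\langle\sigma_o\sigma_y\rangle_\beta\geq e^{\eta'|y|}\langle\sigma_o\sigma_y\rangle_{\beta'}$ for large $|y|$. By \eqref{eq:ghs}, the sums $\sum_{|y|=n}\hat r(0)(o,y)$ grow exponentially. They are also at most $\|\hat r(0)\|_\theta\,d^{n\theta}$. Hence $\|\hat r(0)\|_\theta=\infty$ for small $\theta>0$.
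\end{proof}

\subsection{An oscillating solution}
The instability at frequency zero forces an instability at nonzero frequencies.

\begin{lemma}\label{lem:freq}
If $0<\theta<\theta_*$, then the set of $\omega>0$ with $\|\hat r(i\omega)\|_\theta=\infty$ has positive Lebesgue measure.
\end{lemma}

\begin{proof}
Suppose not. Then, by complex conjugation, $\|\hat r(i\omega)\|_\theta<\infty$ for almost every real $\omega$. The function $\hat r_n$ is analytic on $\operatorname{Re}\zeta>-\eta_0$, with values in a finite-dimensional normed space. Hence
\[
 f_n(\zeta)=\tfrac1n\log^+\|\hat r_n(\zeta)\|_\theta
\]
is continuous and subharmonic there. On $\operatorname{Re}\zeta\geq0$ the $f_n$ are uniformly bounded, since $\|\hat r_n(\zeta)\|_\theta\leq Cd^n$. On the imaginary axis they tend to zero almost everywhere. Bounding $f_n$ by its Poisson integral, we see that $f_n(\zeta)\to0$ for each real $\zeta>0$.

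Given $s\in(0,1)$, choose $\zeta>0$ with $(1-s)\zeta=s\eta_0$. As $r\geq0$, H\"older's inequality in time gives $\hat r_n(0)\leq\hat r_n(\zeta)^{1-s}\hat r_n(-\eta_0)^s$ entrywise. By \eqref{eq:holder} and \eqref{eq:decay},
\[
 \|\hat r_n(0)\|_{(1-s)\theta+s/2}\leq e^{o(n)-s\eta_0n}.
\]
This is summable, so $\theta_*\leq(1-s)\theta+s/2$. For small $s$ this is a contradiction.
\end{proof}

\begin{lemma}\label{lem:eigen}
Suppose that $0<\theta\leq\frac12$, $b\lambda(\theta)<1+\gamma$ and $\|\hat r(i\omega)\|_\theta=\infty$. Then there is a $u:\V\to\mathbb C$ with
\[
 u(o)=1,\qquad[u]_\theta\leq1,\qquad u=bP\hat a(i\omega)u .
\]
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the closure in $\|\cdot\|_\theta$ of the invariant kernels of finite range. It is a unital Banach algebra. It contains every invariant kernel dominated by a multiple of $\cK$, and in particular $\hat a(i\omega)$ and $B=bP\hat a(i\omega)$.

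Suppose that $I-B$ has a left inverse in $\mathcal A$. The columns of $R(i\omega)$ lie in $\ell^2\subset\ell^{1/\theta}$, so by \eqref{eq:resolvent} this inverse equals $R(i\omega)$. But then $\hat r(i\omega)=\hat a(i\omega)R(i\omega)$ belongs to $\mathcal A$, contrary to our assumption.

The left ideal $\mathcal A(I-B)$ is therefore proper. It contains no invertible element, so its distance to $I$ is one. By the Hahn--Banach theorem, there is a linear functional $\ell$ on $\mathcal A$ which vanishes on this ideal and has $\ell(I)=\|\ell\|=1$. Put $u(y)=\ell(J_y)$, so that $u(o)=1$. For $K$ of finite range we have $\ell(K)=(Ku)(o)$. Rotating the phases of the entries of $K$ does not change its norm, and so $[u]_\theta\leq1$. The formula for $\ell$ then extends to all of $\mathcal A$. In particular $((I-B)u)(x)=\ell(J_x(I-B))=0$ for every $x$.
\end{proof}

\section{The periodic orbits}\label{sec:orbits}

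For a function $U$ on $\mathbb R\times\V$, write $U^*(x)=\sup_t|U_x(t)|$. Suppose that $U$ is measurable and real, that $U^*\leq1$, and that $\cK U^*$ is finite everywhere. Run the centred dynamics with $H=H_0+U$, started from $\nu$ at time $t_0$.

Moving the starting time further back amounts to switching $U$ on before $t_0$. Integrate the derivative from Lemma~\ref{lem:short} along the segment between the two fields, and use \eqref{eq:keya}. The expectation of $f$ at time $t$ then changes by at most
\begin{equation}\label{eq:memory}
 Ce^{-\gamma(t-t_0)}\sum_x\|\partial_xf\|_\infty(\cK U^*)(x).
\end{equation}
So the law at time $t$ converges as $t_0\to-\infty$. Call the limit $\mu^U_t$, and its magnetisation $m^U(t)$. These measures are concentrated, and satisfy the forward equation for the field $H_0+U-bPm^U$. They are periodic if $U$ is. The same use of \eqref{eq:keya} gives
\begin{equation}\label{eq:lipU}
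 (m^U-m^{U'})^*\leq C\cK(U-U')^* .
\end{equation}

Define the nonlinear remainder
\[
 N^U=m^U-m_0-a*U,\qquad(a*U)(t)=\int_0^\infty a(\tau)U(t-\tau)\,d\tau .
\]
Let $W(x,y)=(2d)^{-\dist(x,y)}$, and note that $\|W\|_\theta\leq2$ for all $\theta$.

\begin{lemma}\label{lem:remainder}
There is an $\alpha>0$, depending only on $(\rho,b_0,d)$, such that for all $k\in[1,1+\alpha]$,
\[
 (N^U)^*\leq M\bigl((\cK+W)U^*\bigr)^k .
\]
\end{lemma}

\begin{proof}
Fix $x$ and $t$, and put $A=((\cK+W)U^*)(x)$. We may assume $A>0$. For $\tau\geq0$, replace $U$ by zero before time $t-\tau$. By \eqref{eq:memory} and \eqref{eq:keya}, this changes $N^U_x(t)$ by at most $Ce^{-\gamma\tau}A$. To the truncated field we apply Lemma~\ref{lem:short}, with the tame function $w=WU^*\geq U^*$. Thus
\[
 |N^U_x(t)|\leq Ce^{-\gamma\tau}A+Me^{M\tau}A^2 .
\]
If $A\leq1$, choose $\tau$ with $e^{(M+\gamma)\tau}=1/A$, and take $\alpha=\gamma/(M+\gamma)$. If $A>1$, take $\tau=0$, in which case the second term is absent.
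\end{proof}

\begin{proposition}\label{pro:orbit}
For all $\omega$ in a subset of $(0,\infty)$ of positive measure, the Ising dynamics has an orbit $(\mu_t)$ of period $2\pi/\omega$ which consists of concentrated measures and satisfies $\int_0^{2\pi/\omega}e^{-i\omega t}\mu_t\,dt\neq0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:threshold} and the continuity of $\lambda$, we may choose $k\in(1,1+\alpha]$ and $\theta$ with
\[
 0<\theta<\theta_*<k\theta<\tfrac12,\qquad b\lambda(\theta)<1+\gamma .
\]
Then $\|\cK\|_\theta$, $\|\cK\|_{k\theta}$ and $\|\hat r(0)\|_{k\theta}$ are finite. Take $\omega$ from Lemma~\ref{lem:freq} and $u$ from Lemma~\ref{lem:eigen}. The function $U^0(t)=\operatorname{Re}(e^{i\omega t}u)$ satisfies $U^0=bP(a*U^0)$. In this proof, $M$ may depend on all these choices, but not on the small amplitude $\delta\in(0,\frac12)$ introduced next.

Consider the Fr\'echet space of real functions $X$ on $\mathbb R\times\V$ which are continuous and $2\pi/\omega$-periodic in time, with the seminorms $X^*(x)$. The set
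\[
 \mathcal C=\{X:[X^*]_{k\theta}\leq\delta/2\}
\]
is closed and convex. For $X\in\mathcal C$, put
\[
 U=\delta U^0+X,\qquad\Phi(X)=bP\bigl(N^U+r*(bPN^U)\bigr).
\]
By \eqref{eq:dual}, $U^*\leq1$ and $\cK U^*$ is finite, so $N^U$ is defined.

We first check that $\Phi$ preserves $\mathcal C$. We have $(\cK+W)U^*\leq A_1+A_2$, with $[A_1]_\theta\leq M\delta$ and $[A_2]_{k\theta}\leq M\delta$. By \eqref{eq:dual},
\[
 [A_1^k]_{k\theta}\leq[A_1]_\theta^k\leq M\delta^k,\qquad[A_2^k]_{k\theta}\leq\|A_2\|_\infty^{k-1}[A_2]_{k\theta}\leq M\delta^k .
\]
Lemma~\ref{lem:remainder} now gives $[(N^U)^*]_{k\theta}\leq M\delta^k$. Since $r\geq0$ and $\|\hat r(0)\|_{k\theta}<\infty$, also $[\Phi(X)^*]_{k\theta}\leq M\delta^k$. This is at most $\delta/2$ when $\delta$ is small, and we fix such a $\delta$.

Next, $\cK$ is the limit of its finite-range truncations in both $\|\cdot\|_\theta$ and $\|\cdot\|_{k\theta}$, and so is $\hat r(0)$ in $\|\cdot\|_{k\theta}$. Hence, at each vertex, the spatial sums in \eqref{eq:lipU}, in $a*U$ and in $r*(bPN^U)$ converge uniformly over $\mathcal C$. It follows that $\Phi$ is continuous. Moreover, $m^U_x$ is $2$-Lipschitz in time, and convolution with an integrable function maps bounded families to equicontinuous ones. By the Arzel\`a--Ascoli theorem, $\Phi(\mathcal C)$ is relatively compact. The Schauder--Tychonoff theorem provides a fixed point $X=\Phi(X)$.

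By \eqref{eq:volterra}, this fixed point satisfies $r*(bPN^U)=a*X$. All the sums and integrals involved converge absolutely, by the bounds above. Therefore $X=bP(N^U+a*X)$, and
\[
 U=\delta U^0+X=bP(a*U+N^U)=bP(m^U-m_0).
\]
The field driving $\mu^U$ is thus $H_0+U-bPm^U=H_0-bm_0=h$. In other words, $\mu^U$ solves the forward equation of the Ising dynamics itself, and $\mu^U_t=\mu^U_0S_t$.

Finally, the expectation of $b(P\sigma)_o-bm_0$ under $\mu^U_t$ is $\delta\cos\omega t+X_o(t)$, where $|X_o|\leq\delta/2$. Its time average against $\cos\omega t$ is at least $\delta/2-\delta/\pi>0$.
\end{proof}

\begin{lemma}\label{lem:average}
The time average of a periodic orbit is stationary and not reversible.
\end{lemma}

\begin{proof}
Let $\bar\mu$ be the average over one period. It is clearly stationary. The orbit is not constant, so some Fourier coefficient $\xi$, the average of $e^{-i\omega t}\mu_t$ with $\omega\neq0$, is a nonzero complex measure. It has a bounded density $F$ with respect to $\bar\mu$, and $\xi S_t=e^{i\omega t}\xi$. Thus $S_t^*F=e^{i\omega t}F$, where $S_t^*$ is the adjoint of $S_t$ on $L^2(\bar\mu)$. If $\bar\mu$ were reversible, then $S_t$ would be self-adjoint, and could not have a nonreal eigenvalue.
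\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Combine Proposition~\ref{pro:orbit} with Lemma~\ref{lem:average}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Proposition~\ref{pro:orbit} shows that (1) implies (2), and Lemma~\ref{lem:average} that (2) implies (3). If $\beta\leq\beta_c$, then the Gibbs measure is unique. At $\beta_c$ itself, this is Hutchcroft's theorem for nonamenable Cayley graphs \cite[Theorem~1.1]{Hut1}. The Gibbs measure is then the only stationary measure, so (3) implies (1).

Theorem~\ref{thm:field} with $h=0$ now shows that $\beta_c\leq b/d$ for any fixed $b\in(1,b_1)$ and all large $d$. Together with $\beta_c\geq1/d$, this gives $\beta_cd\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amen}]
On an amenable Cayley graph, the Gibbs measure is unique for all $\beta>0$ and $h\neq0$ \cite{JS}. It is then the only stationary measure, and Lemma~\ref{lem:average} excludes periodic orbits. If the group is nonamenable, take $\rho=\frac12$, $b\in(1,b_1)$ and $h=h_c(b)/2$. By Remark~\ref{rem:thom}, the group has a Cayley graph to which Theorem~\ref{thm:field} applies.
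\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
Take the orbits of Proposition~\ref{pro:orbit}. Their first Fourier coefficient is nonzero, so their minimal period is $2\pi/\omega$.

For local $f$, Lemma~\ref{lem:poincare} gives $\Var_{\mu_0}(S_tf)\leq Ce^{-2\kappa t}\tn f_1^2$. So for $\mu_0$-almost every $\sigma$, the Lipschitz function $t\mapsto S_tf(\sigma)-\mu_t(f)$ is square integrable, and hence tends to zero. Applying this to a countable dense set of local functions proves the claim about attraction.

Finally, eigenvectors of a Hilbert space contraction for distinct eigenvalues of modulus one are orthogonal, and $L^2(\bar\mu)$ is separable. By the proof of Lemma~\ref{lem:average}, a given measure $\bar\mu$ can therefore be the time average of our orbit for only countably many $\omega$.
\end{proof}

\end{document}
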